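\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbP}{\mathbb P}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mbE}{\mathbb E}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\ok}{\overline\kappa}
\newcommand{\hc}{\widehat c}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\DZ}{\mathrm{DZ}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\d{{\partial}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
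\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Counterexamples to the generalized Virasoro conjecture]{Counterexamples to the Virasoro conjecture for cohomological field theories and symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guo and Zhang, following Eguchi--Hori--Xiong and Dubrovin--Zhang, conjectured that every homogeneous cohomological field theory (CohFT) satisfies the Virasoro constraints. We show that this is false in every positive genus, even if the constraint $L_0$ is assumed, and that in every genus $g\ge 3$ the constraints $L_{-1},L_0,L_1$ do not imply $L_2$. We also construct a closed symplectic manifold whose Gromov--Witten invariants satisfy $L_0$ and violate $L_1$, and we show that for a projective target the constraints do not follow from the Kontsevich--Manin axioms.
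\end{abstract}


\maketitle

\section{Introduction}

The intersection numbers of psi classes on the moduli spaces $\oM_{g,n}$ of stable curves can be described either by the KdV hierarchy or by a sequence of linear differential equations $L_m\tau=0$, $m\ge-1$, called the \emph{Virasoro constraints}. Eguchi, Hori, Xiong, and Katz \cite{EHX97,EJX98} conjectured similar constraints for the Gromov--Witten invariants of every smooth projective variety. Dubrovin and Zhang~\cite{DZ99} constructed the operators $L_m$ for an arbitrary Frobenius manifold, so that the constraints make sense for any homogeneous \emph{cohomological field theory} (CohFT) in the sense of~\cite{KM94}. The statement that they always hold was formulated by Guo and Zhang \cite[Conjectures~1 and~2]{GZ25} as the \emph{ancestor} and the \emph{generalized Virasoro conjectures}. It would make the original conjecture a consequence of the geometry of $\oM_{g,n}$ alone.

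\medskip

The constraints are known in genus $0$ \cite{LT98,DZ99,GZ25}, and in all genera for semisimple theories \cite{Giv01,Tel12,GZ25}. They have also been proved for several classes of nonsemisimple targets, including curves~\cite{OP06}, orbifold curves~\cite{HJ+26}, certain products~\cite{Tse26}, and complete intersections (see \cite{GZZ26} for the ambient genus $1$ theory in the Fano case and \cite{Ope26} for the general case). For an arbitrary target, X.~Liu used tautological relations to reduce all the constraints in genus $1$ and~$2$ to the constraint $L_1$ \cite{Liu01,Liu02}. As far as we know, it was undecided whether $L_1$ follows from the CohFT axioms and $L_0$, and whether Liu's reduction continues to higher genera.

\medskip

\begin{remark}\label{remark:constant}
The constraint $L_0$ follows from homogeneity, except for one numerical identity in genus $1$. For projective varieties this is the Libgober--Wood identity~\cite{LW90}, and it is known to be a real restriction on the grading \cite{Bor97,Get99}. It is easy to violate it by a CohFT of rank~$2$, so the literal conjecture fails for a superficial reason. All our other examples satisfy $L_0$.
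\end{remark}

\medskip

Brauer and Buryak~\cite{BB21} treat the two Poisson brackets of the Dubrovin--Zhang hierarchy as rational Miura transforms of the genus $0$ brackets and, without semisimplicity, identify them up to genus $1$ in the \emph{normal coordinates} of~\cite{BDGR18}. In these coordinates the part of the potential given by a differential polynomial drops out of both brackets. Thus the bihamiltonian structure, which produces the Virasoro constraints in genus~$0$ \cite{DZ99}, has no control over this part. The operators $L_m$, however, do act on it. Our main examples in genus $g\ge2$ are deformations of a CohFT that change its potential only by a differential polynomial. We obtain them from classes vanishing on the boundary of $\oM_{g,n}$, by adapting a construction that Pandharipande and Zvonkine~\cite{PZ19} used to produce nontautological CohFTs.

\medskip

In this way we get CohFTs whose first false constraint is $L_1$ in any given genus $g\ge2$, or $L_2$ in any given genus $g\ge 3$. In particular, Liu's reduction cannot be extended to any genus $g\ge3$ by relations on $\oM_{g,n}$. In genus $1$ we violate $L_1$ by a CohFT of rank $3$, and also by the actual Gromov--Witten invariants of a symplectic manifold of dimension $10$. None of our examples is the Gromov--Witten theory of a projective variety, so they do not contradict the original conjecture. They show that a proof of it has to use more than the axioms and more than symplectic geometry.

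\medskip

\noindent{\bf Notations and conventions.}
\begin{itemize}
\item Repeated upper and lower Greek indices are summed. Cohomology has complex coefficients.
\item We write $[n]:=\{1,\ldots,n\}$ and $(s)_j:=s(s+1)\cdots(s+j-1)$.
\item Forgetful maps are denoted by $\pi$. On $\oM_{g,n}$ we use the classes $\psi_i$, $\kappa_j:=\pi_*\psi_{n+1}^{j+1}$, and $\lambda_j:=c_j(\mbE)$, where $\mbE$ is the Hodge bundle.
\item A class on $\oM_{g,n}$ has \emph{dimension} $k$ if it lies in $H^{2(3g-3+n-k)}(\oM_{g,n})$.
\end{itemize}

\medskip

\section{Cohomological field theories}

Let $V$ be a vector space of dimension $N$ with a symmetric nondegenerate form $(\cdot,\cdot)$ and a vector~$e$. We choose a basis $e_1=e,e_2,\ldots,e_N$, denote the dual basis by $e^\alpha$, and put $\eta^{\alpha\beta}:=(e^\alpha,e^\beta)$.

\begin{definition}[\cite{KM94}]
A \emph{CohFT} is a collection of $S_n$-equivariant linear maps $c_{g,n}\colon V^{\otimes n}\to H^{\mathrm{even}}(\oM_{g,n})$, $2g-2+n>0$, with the following properties.
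\begin{enumerate}
\item $c_{g,n+1}(v_1,\ldots,v_n,e)=\pi^*c_{g,n}(v_1,\ldots,v_n)$ and $c_{0,3}(v_1,v_2,e)=(v_1,v_2)$.
\item For $g=g_1+g_2$ and $[n]=I_1\sqcup I_2$, the pullback of $c_{g,n}(v_1,\ldots,v_n)$ under the corresponding gluing map is $c_{g_1,|I_1|+1}(v_{I_1},e_\alpha)\otimes c_{g_2,|I_2|+1}(v_{I_2},e^\alpha)$.
\item Its pullback under the gluing map $\oM_{g-1,n+2}\to\oM_{g,n}$ is $c_{g-1,n+2}(v_1,\ldots,v_n,e_\alpha,e^\alpha)$.
\end{enumerate}
\end{definition}

\begin{definition}
Suppose that $V$ is graded, with $\deg e_\alpha=q_\alpha$ and $q_1=0$, and that $(e_\alpha,e_\beta)=0$ unless $q_\alpha+q_\beta=\delta$. A CohFT is \emph{homogeneous} if for some $r\in V$
$$
\Deg c_{g,n}(e_{\alpha_1},\ldots,e_{\alpha_n})+\pi_*c_{g,n+1}(e_{\alpha_1},\ldots,e_{\alpha_n},r)=\Big(\sum q_{\alpha_i}+\delta(g-1)\Big)c_{g,n}(e_{\alpha_1},\ldots,e_{\alpha_n}),
$$
where $\Deg$ multiplies $H^{2i}$ by $i$.
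\end{definition}

\medskip

Define operators $\mu$ and $A$ on $V$ and a number $\nu$ by
$$
\mu e_\alpha=\mu_\alpha e_\alpha,\quad \mu_\alpha:=q_\alpha-\frac\delta2,\qquad (Av_1,v_2):=c_{0,3}(r,v_1,v_2),\qquad \nu:=\frac{3-\delta}{2}.
$$
Let $t^\alpha_d$, $d\ge0$, be formal variables and $t_d:=t^\alpha_de_\alpha$. The \emph{correlators} and the \emph{potential} are
\begin{gather*}
\la\tau_{d_1}(v_1)\cdots\tau_{d_n}(v_n)\ra_g:=\int_{\oM_{g,n}}c_{g,n}(v_1,\ldots,v_n)\prod\psi_i^{d_i},\\
\cF=\sum_{g\ge0}\eps^{2g}\cF_g:=\sum_{g,n}\frac{\eps^{2g}}{n!}\sum_{d_1,\ldots,d_n}\la\tau_{d_1}(t_{d_1})\cdots\tau_{d_n}(t_{d_n})\ra_g.
\end{gather*}
We abbreviate $\tau_0(v)$ to $v$.

\medskip

\begin{example}\label{example:TFT}
Let $W$ be a graded space with a symmetric nondegenerate form that pairs degree $q$ with degree $\delta-q$. Put $V:=\mbC e\oplus W\oplus\mbC p$, where $\deg p=\delta$, the vectors $e$ and $p$ are isotropic and orthogonal to $W$, and $(e,p)=1$. We take $e_2,\ldots,e_{N-1}\in W$ and $e_N=p$. The rules
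$$
ww'=(w,w')p,\qquad pw=p^2=0,\qquad w,w'\in W,
$$
make $V$ a Frobenius algebra with unit $e$, in which $e_\alpha e^\alpha=Np$. Its topological field theory
$$
c^W_{g,n}(v_1,\ldots,v_n):=\big(v_1\cdots v_n,(Np)^g\big)\in H^0(\oM_{g,n})
$$
is a homogeneous CohFT with $r=0$. It equals $N\prod(p,v_i)$ in genus $1$ and vanishes in genus $g\ge2$.
\end{example}

\medskip

\section{The Virasoro constraints and the Dubrovin--Zhang hierarchy}

\subsection{The Virasoro conjecture for CohFTs}

Consider a homogeneous CohFT. For $m\ge-1$ and $a\in\mbZ$ define constants by
$$
\Big(A+\big(\mu+\tfrac32\big)z+z^2\d_z\Big)^{m+1}e_\alpha z^a=\sum_bC^{\beta,b}_{m;\alpha,a}e_\beta z^b.
$$
Let $\widetilde t^1_1:=t^1_1-1$, and $\widetilde t^\alpha_a:=t^\alpha_a$ otherwise. Following \cite{GZ25}, put
\begin{align}
L_m:={}&\frac{(A^{m+1}t_0,t_0)}{2\eps^2}-\frac14\sum_{i+j=m}\tr\Big(A^i\big(\mu+\tfrac12\big)A^j\big(\mu-\tfrac12\big)\Big)\label{eq:Lm}\\
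&+\sum_{a,b\ge0}C^{\beta,b}_{m;\alpha,a-1}\widetilde t^\alpha_a\frac{\d}{\d t^\beta_b}-\frac{\eps^2}{2}\sum_{a,b\ge0}(-1)^aC^{\gamma,b}_{m;\beta,-a-2}\eta^{\alpha\beta}\frac{\d^2}{\d t^\alpha_a\d t^\gamma_b}.\notag
\end{align}
These operators satisfy $[L_m,L_n]=(m-n)L_{m+n}$. We denote by $X_m$ the vector field forming the first order part of $L_m$, and we write
$$
\tau:=\exp(\eps^{-2}\cF),\qquad \tau^{-1}L_m\tau=\sum_{g\ge0}\eps^{2g-2}\cL_{g,m}.
$$

\begin{conjecture}[\cite{GZ25}]\label{conjecture:Virasoro}
For every homogeneous CohFT, $\cL_{g,m}=0$ for all $g\ge0$ and $m\ge-1$.
\end{conjecture}

\medskip

This is the ancestor conjecture of \cite{GZ25} at the origin, for theories with a flat unit. In all our examples $[\mu,A]=A$. Then $\tau$ is also the total descendant potential for the calibration normalized at the origin, and \eqref{eq:Lm} are the usual descendant operators. So the examples apply to both conjectures of~\cite{GZ25}. When $[\mu,A]=A$, we have
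\begin{align}
L_1={}&\sum_{a\ge0}\widetilde t^\alpha_a\left(\big(\mu_\alpha+a+\tfrac12\big)_2\frac{\d}{\d t^\alpha_{a+1}}+2(\mu_\alpha+a+1)A^\beta_\alpha\frac{\d}{\d t^\beta_a}+(A^2)^\beta_\alpha\frac{\d}{\d t^\beta_{a-1}}\right)\label{eq:L1}\\
&+\frac{\eps^2}{2}\big(\tfrac14-\mu_\alpha^2\big)\eta^{\alpha\beta}\frac{\d^2}{\d t^\alpha_0\d t^\beta_0}+\frac{(A^2t_0,t_0)}{2\eps^2},\notag
\end{align}
where $\d/\d t^\beta_{-1}:=0$, and hence
\begin{align}
\cL_{g,1}|_{t=0}={}&-(\nu)_2\la\tau_2(e)\ra_g-(2\nu+1)\la\tau_1(r)\ra_g-\la Ar\ra_g\label{eq:L1 at zero}\\
&+\frac12\big(\tfrac14-\mu_\alpha^2\big)\Big(\la e_\alpha,e^\alpha\ra_{g-1}+\sum_{g_1+g_2=g}\la e_\alpha\ra_{g_1}\la e^\alpha\ra_{g_2}\Big).\notag
\end{align}

\medskip

We will use three known facts about an arbitrary homogeneous CohFT. First, $\cL_{0,m}=0$ for all $m$ \cite[Theorem~1]{GZ25}. Second, $L_{-1}\tau=0$, which is the string equation. Third, homogeneity and the dilaton equation give $\cL_{g,0}=0$ for $g\ne1$ and
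\begin{gather}\label{eq:L0}
\cL_{1,0}=\frac{\delta N}{48}-\frac14\tr\mu^2-\la r\ra_1.
\end{gather}

\begin{definition}
A homogeneous CohFT has \emph{type} $(g,m)$ if $(g,m)$ is the lexicographically smallest pair such that $\cL_{g,m}\ne0$.
\end{definition}

Since $L_1$ and $L_2$ generate all the higher operators, a type has to be $(1,0)$, $(g,1)$, or $(g,2)$ with $g\ge1$. The results of \cite{Liu01,Liu02} exclude the types $(1,2)$ and $(2,2)$ in Gromov--Witten theory.

\medskip

\subsection{Gromov--Witten theory}

Let $X$ be a closed symplectic manifold of real dimension $2\delta$ with $H^{\mathrm{odd}}(X)=0$. We call a $\mbZ$-grading of the ring $V=H^*(X)$ \emph{admissible} if $c_1(X)$ lies in degree~$1$ and the Poincar\'e form pairs degree $q$ with degree $\delta-q$. One example is half the cohomological degree, which we call the \emph{standard} grading. For a projective $X$ another one is the Hodge grading $\deg H^{i,j}=i$, used in the original conjecture.

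The Virasoro constraints for $X$ are the equations $L_m\tau=0$, where $\tau$ is the total descendant potential over the Novikov ring, $r=c_1(X)$, and $A$ is the cup product with $r$. Formula \eqref{eq:L1 at zero} remains valid. For the standard grading, the constraint $L_0$ is equivalent to the vanishing of
\begin{gather}\label{eq:defect}
D(X):=\tr\mu^2-\frac{\delta}{12}\chi(X)-\frac16\int_Xc_1c_{\delta-1},
\end{gather}
see \cite{EHX97,Get99}.

\medskip

\subsection{The Dubrovin--Zhang hierarchy}

We use the description given in \cite[Sections~3 and~4]{BB21}. Identify $\d_x$ with $\d/\d t^1_0$ and put
$$
v^{\tp;\alpha}:=\eta^{\alpha\beta}\d_x\frac{\d\cF_0}{\d t^\beta_0},\qquad w^{\tp;\alpha}:=\eta^{\alpha\beta}\d_x\frac{\d\cF}{\d t^\beta_0}.
$$
There is a unique rational Miura transformation $v\mapsto w$, with denominators that are powers of~$v^1_x$, sending $v^\tp$ to $w^\tp$. The \emph{Dubrovin--Zhang (DZ) hierarchy} and its Poisson operators $K_1^\DZ,K_2^\DZ$ are the images under this transformation of the genus $0$ hierarchy and of the operators
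\begin{gather}\label{eq:genus 0 operators}
K_1^{\alpha\beta}=\eta^{\alpha\beta}\d_x,\qquad K_2^{\alpha\beta}=\big((1-q_\gamma)v^\gamma+r^\gamma\big)c^{\alpha\beta}_\gamma\d_x+\big(\tfrac12-\mu_\beta\big)c^{\alpha\beta}_\gamma v^\gamma_x,
\end{gather}
where $c^{\alpha\beta}_\gamma$ are the structure constants of the Frobenius manifold.

By \cite[Proposition~7.2]{BDGR18}, there is a unique differential polynomial $\cP$ of degree $-2$ (here $\deg\d_x=1$ and $\deg\eps=-1$) such that the genus $g$ part of $\cF^\red:=\cF+\cP(w^\tp)$ contains no monomials $\prod t^{\alpha_i}_{d_i}$ with $\sum d_i\le2g-2$. The \emph{normal coordinates} are the dependent variables obtained by using $\cF^\red$ in place of $\cF$ in the definition of $w^\tp$.

\medskip

\subsection{The counterexamples}

Our first theorem realizes all the types that were not excluded above.

\begin{theorem}\label{theorem:main}
Conjecture~\ref{conjecture:Virasoro} is false. More precisely, let $(g,m)$ be the pair $(1,0)$, a pair $(g,1)$ with $g\ge1$, or a pair $(g,2)$ with $g\ge3$.
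\begin{enumerate}
\item There is a homogeneous CohFT of type $(g,m)$ that satisfies the constraints $L_j$, $j<m$, in all genera. Its classes are tautological, and its degrees are rational with $0\le q_\alpha\le\delta$.
\item If $g\ge2$, this CohFT can be chosen to satisfy all the constraints in the genera different from $g$ and to have polynomial operators $K_1^\DZ,K_2^\DZ$. In the normal coordinates, its DZ hierarchy and both operators coincide with those of a CohFT that satisfies all the Virasoro constraints.
\end{enumerate}
\end{theorem}

\medskip

The second theorem concerns theories on the cohomology of a manifold.

\begin{theorem}\label{theorem:geometric}\leavevmode
\begin{enumerate}
\item There is a closed simply connected symplectic $10$-manifold $X$ with $H^{\mathrm{odd}}(X)=0$ whose Gromov--Witten invariants satisfy $L_0$ for the standard grading. For every admissible grading for which they satisfy $L_0$, they violate $L_1$ in genus $1$.
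\item The Gromov--Witten CohFT of a K3 surface, with the Hodge grading, can be changed in a single genus $g$ so that it becomes a homogeneous CohFT of type $(g,1)$ if $g\ge3$, or of type $(g,2)$ if $g$ is sufficiently large.
\item There is a system of classes on $H^*(\mbP^4)$ that satisfies all the axioms for Gromov--Witten classes from \cite[Section~2]{KM94}, including the divisor, mapping to a point, and motivic axioms, and violates $L_1$.
\end{enumerate}
\end{theorem}

The theorems are proved in Sections~\ref{section:proof of main} and~\ref{section:proof of geometric}.

\medskip

\section{Deforming a CohFT by a minimal class}

This section contains the lemmas needed for both proofs. We begin with the undeformed theory.

\begin{lemma}\label{lemma:restriction}
A power series that is annihilated by $X_{-1}$ and vanishes at $t^1_0=0$ is zero. If $m\ge0$ and $L_{m-1}\tau=0$, then $X_{-1}\cL_{g,m}=0$ for all $g$.
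\end{lemma}
\begin{proof}
The coefficient of $\d/\d t^1_0$ in $X_{-1}=\sum\widetilde t^\alpha_{a+1}\d/\d t^\alpha_a$ is the invertible series $t^1_1-1$. The first claim follows by looking at the lowest power of $t^1_0$. The relation $[L_m,L_{-1}]=(m+1)L_{m-1}$ gives $L_{-1}L_m\tau=0$, and together with $L_{-1}\tau=0$ this is the second claim.
\end{proof}

\medskip

\begin{lemma}\label{lemma:TFT}
The CohFT $c^W$ satisfies all the Virasoro constraints provided that
\begin{gather}\label{eq:balance}
12\tr\mu^2=\delta N.
\end{gather}
\end{lemma}
\begin{proof}
For dimension reasons,
\begin{gather}\label{eq:genus 0 vanishing}
\int_{\oM_{0,n}}\prod\psi_i^{d_i}=0\quad\text{if at most two of the $d_i$ are zero.}
\end{gather}
For $f\in W$ we have
\begin{gather}\label{eq:genus 0 classes}
c_{0,n+1}(v_1,\ldots,v_n,p)=\prod_j(p,v_j),\qquad c_{0,n+1}(v_1,\ldots,v_n,f)=\sum_i(f,v_i)\prod_{j\ne i}(p,v_j).
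\end{gather}
Since $(p,t_d)=t^1_d$, it follows that
\begin{gather}\label{eq:one-point vanishing}
\frac{\d\cF_0}{\d t^\alpha_a}\bigg|_{t^1_0=0}=0\quad\text{for }\alpha\ne1.
\end{gather}

The constraint $L_0$ holds by \eqref{eq:L0}. Let $m\ge1$ and assume that $L_{m-1}\tau=0$. Since $A=0$, the second order part of $L_m$ contains only derivatives $\d^2/\d t^\alpha_a\d t^\beta_b$ with $\eta^{\alpha\beta}\ne0$. The series $\cF_1$ depends only on the variables $t^1_*$, and $\eta^{11}=0$. Hence $\cL_{g,m}=0$ for $g\ge2$.

By Lemma~\ref{lemma:restriction}, it remains to show that $\cL_{1,m}$ vanishes at $t^1_0=0$. There $\cF_1$ depends only on~$t^1_1$, so $X_m\cF_1=0$. The products of first derivatives of $\cF_0$ and $\cF_1$ vanish by \eqref{eq:one-point vanishing}. Finally, if $\eta^{\alpha\beta}\ne0$, then $e_\alpha e_\beta\in\mbC p$, so $\d^2\cF_0/\d t^\alpha_a\d t^\beta_b$ vanishes by \eqref{eq:genus 0 vanishing}.
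\end{proof}

\medskip

Fix $h\ge2$. As in \cite{PZ19}, a class on $\oM_{h,n}$ is called \emph{minimal} if its pullback under every gluing map is zero. Suppose that we have a CohFT $c$ and an isotropic subspace $P=\mbC p\oplus P'\subset V$ such that
\begin{itemize}
\item[(a)] $(p,e)=1$ and $(P',e)=0$;
\item[(b)] formulas \eqref{eq:genus 0 classes} hold for all $f\in P'$;
\item[(c)] a class $c_{g,n}$ with $g\ge1$ vanishes if one of its arguments is in $P$.
\end{itemize}
For $c=c^W$ any isotropic subspace $P'\subset W$ will do. Given a minimal class $\xi\in H^{\mathrm{even}}(\oM_{h,n})$ and vectors $f_1,\ldots,f_n\in P'$, define
\begin{gather}\label{eq:Delta}
\Delta^\xi_{h,s}(v_1,\ldots,v_s):=\sum_{\iota\colon[n]\hookrightarrow[s]}\ \prod_{i=1}^n(f_i,v_{\iota(i)})\prod_{j\notin\iota([n])}(p,v_j)\cdot\pi_\iota^*\xi,
\end{gather}
where $\pi_\iota\colon\oM_{h,s}\to\oM_{h,n}$ keeps the points $\iota(1),\ldots,\iota(n)$. We put $\Delta^\xi_{g,s}:=0$ for $g\ne h$. The next lemma is a variant of the construction in \cite{PZ19} for a purely even space $V$.

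\begin{lemma}\label{lemma:CohFT}
Let $\Delta$ be a linear combination of maps \eqref{eq:Delta} that is finite for each $s$. Then $c+\Delta$ is a CohFT.
\end{lemma}
\begin{proof}
Equivariance is clear, and Axiom (1) follows from (a). Every argument of $\Delta$ is paired with a vector of $P$. Since $P$ is isotropic, the contraction of two arguments of $\Delta$ is zero, and so is the contraction of two copies of $\Delta$. By (c), the contraction of $\Delta$ with $c_{g,*}$ is zero for $g\ge1$.

On the other hand, take the nonseparating gluing map to $\oM_{h,s}$, or a separating one with $g_1,g_2\ge1$. Its composition with $\pi_\iota$ factors through a gluing map to $\oM_{h,n}$, so the pullback of $\Delta$ is zero.

It remains to check Axiom (2) for $g_1=h$ and $g_2=0$. If $I_2$ contains at least two values of $\iota$, the pullback of $\pi_\iota^*\xi$ vanishes by minimality. If it contains none, the pullback is $\pi_\iota^*\xi\otimes1$, and the points of $I_2$ contribute the factor $\prod_{j\in I_2}(p,v_j)=c_{0,|I_2|+1}(v_{I_2},p)$. If it contains only $\iota(i)$, the pullback is $\pi_{\iota'}^*\xi\otimes1$, where $\iota'$ sends $i$ to the node and otherwise agrees with $\iota$. By (b), summation over $\iota(i)\in I_2$ then gives the factor $c_{0,|I_2|+1}(v_{I_2},f_i)$. These are exactly the terms of $\Delta^\xi_{h,|I_1|+1}(v_{I_1},e_\alpha)\otimes c_{0,|I_2|+1}(v_{I_2},e^\alpha)$.
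\end{proof}

\medskip

In the next two lemmas $c=c^W$, and $f_1,\ldots,f_n\in W$ are nonzero homogeneous vectors spanning an isotropic subspace. Put
$$
a_i:=\delta-\deg f_i,\qquad \nu_i:=\nu+a_i-1,
$$
and suppose that $\xi$ has dimension
\begin{gather}\label{eq:dimension}
k=(2h-2)\nu+\sum_{i=1}^n(1-a_i).
\end{gather}
This says that $\Deg\xi=\big(\sum a_i+\delta(h-1)\big)\xi$. Hence $\hc:=c^W+\Delta^\xi$ is a homogeneous CohFT with $r=0$. Its potential is $\widehat\cF=\cF+\eps^{2h}\Phi$, where $\cF$ is the potential of $c^W$ and
\begin{gather}\label{eq:Phi}
\Phi=\sum_{l\ge0}\frac1{l!}\sum_{d,b}\la d|b\ra\prod_{i=1}^n(f_i,t_{d_i})\prod_{j=1}^lt^1_{b_j},\qquad \la d|b\ra:=\int_{\oM_{h,n+l}}\pi^*\xi\prod_{i=1}^n\psi_i^{d_i}\prod_{j=1}^l\psi_{n+j}^{b_j}.
\end{gather}
The number $\la d|b\ra$ vanishes unless $\sum d_i+\sum(b_j-1)=k$. Introduce the classes
$$
\ell_m:=\sum_{i=1}^n(\nu_i)_{m+1}\psi_i^m-(\nu)_{m+1}\kappa_m\in H^{2m}(\oM_{h,n}).
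$$

\begin{lemma}\label{lemma:criterion}
Assume \eqref{eq:balance}. Then $\hc$ satisfies $L_{-1}$ and $L_0$, and it satisfies all the constraints in the genera different from $h$.
\begin{enumerate}
\item If $k=1$ and $\int\xi\ell_1\ne0$, then $\hc$ has type $(h,1)$.
\item If $k=2$, $\int\xi\ell_2\ne0$, and
\begin{gather}\label{eq:L1 conditions}
\int\xi\big(\ell_1\psi_i+2(\nu_i+1)\psi_i^2\big)=0\quad(i\in[n]),\qquad \int\xi\big(\ell_1\kappa_1+2(\nu+1)\kappa_2\big)=0,
\end{gather}
then $\hc$ has type $(h,2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The constraint $L_0$ holds by \eqref{eq:L0}. Let $m\ge1$. By Lemma~\ref{lemma:TFT}, only the terms containing $\Phi$ contribute to the series $\cL_{g,m}$ of $\hc$. The series $\Phi$ depends on the vectors $t_d$ only through their pairings with the isotropic graded subspace $P$ spanned by $p$ and the $f_i$. So the terms with second derivatives of $\Phi$ and the terms quadratic in $\Phi$ vanish. In the mixed terms, $\cF$ is differentiated along $P$. Such derivatives kill $\cF_1$, and on $\cF_0$ they vanish at $t^1_0=0$ by \eqref{eq:one-point vanishing}. Therefore $\cL_{g,m}=0$ for $g\ne h$, and
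$$
\cL_{h,m}|_{t^1_0=0}=(X_m\Phi)|_{t^1_0=0},\qquad X_m=\sum_{a\ge0}\big(\mu_\alpha+a+\tfrac12\big)_{m+1}\widetilde t^\alpha_a\frac{\d}{\d t^\alpha_{a+m}}.
$$
The series $X_m\Phi$ is given by \eqref{eq:Phi} with $\la d|b\ra$ replaced by
$$
R_m(d|b):=\sum_i(\nu_i+d_i)_{m+1}\la d+m1_i|b\ra+\sum_j(\nu+b_j-1)_{m+1}\la d|b+m1_j\ra-(\nu)_{m+1}\la d|b,m+1\ra,
$$
where $1_i$ is the $i$-th coordinate vector. In particular, $R_m(0|\emptyset)=\int\xi\ell_m$. If we set $t^1_0=0$ and $t_d=0$ for $d\ge1$, then $\cL_{h,m}$ becomes $\prod(f_i,t_0)\int\xi\ell_m$. This proves Part (1), and also that $\cL_{h,2}\ne0$ in Part (2).

To prove that $\cL_{h,1}=0$ in Part (2), it is enough by Lemma~\ref{lemma:restriction} to show that $R_1(d|b)=0$ when all $b_j\ge1$. The dilaton equation gives $R_1(d|b,1)=(2h-2+n+l)R_1(d|b)$, so we may assume that all $b_j\ge2$. We may also assume that $\sum d_i+\sum(b_j-1)=k-1=1$. This leaves $R_1(1_i|\emptyset)$ and $R_1(0|2)$. Since $(s+1)_2-(s)_2=2(s+1)$ and $\la0|2,2\ra=\int\xi(\kappa_1^2+\kappa_2)$, these numbers are the integrals \eqref{eq:L1 conditions}.
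\end{proof}

\medskip

Write $v:=v^\alpha e_\alpha$, $u:=(p,v)=v^1$, and $y_i:=(f_i,v)$.

\begin{lemma}\label{lemma:polynomial}
If $k\le h-1$, then $\Phi=Q(v^\tp)$ for a differential polynomial $Q$ in $u,y_1,\ldots,y_n$ of degree $2h-2$.
\end{lemma}
\begin{proof}
We evaluate everything at $v=v^\tp$, which is the solution of $v=\sum t_dv^d/d!$ in the algebra~$V$. Let $I(s):=\sum t^1_ds^d/d!$ and $J_i(s):=\sum(f_i,t_d)s^d/d!$. Pairing the equation with $p$ and with $f_i$, we get $u=I(u)$ and $y_i=J_i(u)+I'(u)y_i$. Hence $u_x=(1-I'(u))^{-1}$, and for $d\ge0$ and $b\ge2$
\begin{gather}\label{eq:I and J}
J_i^{(d)}(u)=\Big(\frac1{u_x}\d_x\Big)^d\frac{y_i}{u_x},\qquad I^{(b)}(u)=-\Big(\frac1{u_x}\d_x\Big)^{b-1}\frac1{u_x}.
\end{gather}
We claim that
$$
\Phi=\sum_{l\ge0}\frac{u_x^{2h-2+n+l}}{l!}\sum_{d_i\ge0,\ b_j\ge2}\la d|b\ra\prod_{i=1}^nJ_i^{(d_i)}(u)\prod_{j=1}^lI^{(b_j)}(u).
$$
At $t^1_0=0$ we have $u=0$, and the claim is the dilaton equation. The string equation gives $X_{-1}\Phi=0$. Since $X_{-1}u=-1$, the field $X_{-1}$ also annihilates $J_i^{(d)}(u)$ for $d\ge0$ and $I^{(b)}(u)$ for $b\ge1$. So the claim follows from Lemma~\ref{lemma:restriction}.

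The functions \eqref{eq:I and J} have degree $-1$, and their poles in $u_x$ have orders at most $2d+1$ and $2b-1$. Thus $\Phi$ is a finite sum of rational functions of degree $2h-2$ in which the exponent of $u_x$ is at least
$$
2h-2+n+l-\sum(2d_i+1)-\sum(2b_j-1)=2(h-1-k)\ge0.\qedhere
$$
\end{proof}

\medskip

Finally, we need a supply of minimal classes. Let $\theta_0$ be the class on $\oM_{h,0}$ of dimension $0$ and integral $1$. It is minimal. The class $\lambda_h\lambda_{h-1}$ is also minimal, and for $h\ge3$ Faber's intersection number formula \cite{Fab99,BS11} gives
$$
\int_{\oM_{h,0}}\lambda_h\lambda_{h-1}\kappa_{h-3}\kappa_1=\Big(\frac{(2h-1)(2h-3)}{3}-1\Big)\int_{\oM_{h,0}}\lambda_h\lambda_{h-1}\kappa_{h-2}\ne0.
$$
So for $h\ge3$ a multiple $\theta_1$ of $\lambda_h\lambda_{h-1}\kappa_{h-3}$ is a minimal class of dimension $1$ with $\theta_1\kappa_1=\theta_0$. We keep the notation $\theta_0,\theta_1$ for the pullbacks to $\oM_{h,n}$, and we denote the pullback of $\kappa_j$ from $\oM_{h,0}$ by $\ok_j$. The first statement below uses an observation from \cite{BSZ16}.

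\begin{lemma}\label{lemma:minimal}
If $I\subset[n]$ and $|I|\ge n-1$, then $\theta_0\prod_{i\in I}\psi_i$ and $\theta_1\prod_{i\in I}\psi_i$ are minimal. For any minimal class $\xi$ we have $\xi\kappa_j=\xi\big(\ok_j+\sum_i\psi_i^j\big)$.
\end{lemma}
\begin{proof}
The classes $\theta_0,\theta_1$ vanish on the boundary divisors that do not parametrize curves with a rational tail. On a rational tail with $s$ marked points, the product of psi classes has degree at least $s-1>\dim\oM_{0,s+1}$. The second statement holds because $\kappa_j-\ok_j-\sum\psi_i^j$ is a sum of pushforwards under gluing maps.
\end{proof}

\medskip

\section{Proof of Theorem~\ref{theorem:main}}\label{section:proof of main}

We first treat genus $1$, then construct the two infinite series, and then compare the hierarchies.

\medskip

\noindent{\it\underline{Step 1}}. For $W=0$ and $\delta=1$, formula \eqref{eq:L0} gives $\cL_{1,0}=-\frac1{12}$. So this CohFT $c^W$ has type $(1,0)$.

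For type $(1,1)$, let $V=\mbC[\phi]/(\phi^3)$, where $\deg\phi=\frac12$ and $(v_1,v_2)$ is the coefficient of $\phi^2$ in $v_1v_2$. Put
$$
c_{g,n}(v_1,\ldots,v_n):=\sum_{j=0}^g(-1)^j\big(v_1\cdots v_n,(3\phi^2)^{g-j}\big)\lambda_j.
$$
The Hodge bundle splits on a separating boundary divisor and acquires a trivial quotient on the nonseparating one. Since $e_\alpha e^\alpha=3\phi^2$, this is a CohFT. Each class $c_{g,n+1}$ is a pullback from $\oM_{g,n}$, so $\pi_*c_{g,n+1}=0$, and the theory is homogeneous with $\delta=1$ and $r=\frac32\phi^2$. The eigenvalues of $\mu$ are $-\frac12,0,\frac12$, and $\la\phi^2\ra_1=-\frac1{24}$. Hence
$$
\cL_{1,0}=\frac1{16}-\frac18+\frac1{16}=0.
$$

Now we use \eqref{eq:L1} to differentiate $\cL_{1,1}$ twice in the direction $\tau_0(\phi)$ at the origin. The terms containing $A$ do not contribute, because $r\phi=0$. The second order part contributes only through $\la\phi,\phi,\phi,\phi\ra_0$ and $\la\phi,\phi,\phi\ra_0$, which are zero. What remains is
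$$
-2\la\tau_2(e),\phi,\phi\ra_1+\frac32\la\tau_1(\phi),\phi\ra_1=\Big(-2+\frac32\Big)\Big(-\frac1{24}\Big)=\frac1{48}\ne0.
$$

\medskip

\noindent{\it\underline{Step 2}}. We show that condition \eqref{eq:balance} can be arranged. Let $\delta\in[2,3]$ and $a_1,\ldots,a_n\in[0,\delta]$ be rational, where $n\le2$. Let $W$ be the orthogonal sum of
\begin{itemize}
\item $n$ hyperbolic planes with degrees $a_i$ and $\delta-a_i$, whose second basis vectors are the $f_i$;
\item four hyperbolic planes with degrees $\frac\delta2\pm s_j$, $j\in[4]$;
\item $M$ lines of degree $\frac\delta2$.
\end{itemize}
Then \eqref{eq:balance} reads
$$
2\sum_{j=1}^4s_j^2=\frac{\delta(2n+10+M)}{12}-\frac{\delta^2}2-2\sum_{i=1}^n\Big(a_i-\frac\delta2\Big)^2.
$$
The right-hand side is at most $\frac\delta6$ for $M=0$, and it grows with $M$ in steps of $\frac\delta{12}$. So for some $M\ge0$ it lies in $[0,\frac12]$. By the four squares theorem, the equation then has a rational solution, and $|s_j|\le\frac12$. All the degrees are rational and lie in $[0,\delta]$. We use such a space $W$ in Steps 3 and 4, with $h=g$.

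\medskip

\noindent{\it\underline{Step 3}}. For type $(g,1)$, $g\ge2$, take
$$
n=1,\qquad \xi=\theta_0,\qquad a_1=\frac12,\qquad \nu=\frac1{4(g-1)}.
$$
The class $\xi$ is minimal and has dimension $1$, in agreement with \eqref{eq:dimension}. We have $\nu_1=\nu-\frac12$ and $\int\xi\psi_1=\int\xi\kappa_1=2g-2$, so
$$
\int\xi\ell_1=(2g-2)\big((\nu_1)_2-(\nu)_2\big)=-(2g-2)\Big(\nu+\frac14\Big)=-\frac g2.
$$
By Lemma~\ref{lemma:criterion}, the CohFT $\hc$ has type $(g,1)$. In this case the differential polynomial of Lemma~\ref{lemma:polynomial} is just $Q=(2g-2)u_x^{2g-3}\d_xy_1$.

\medskip

\noindent{\it\underline{Step 4}}. For type $(g,2)$, $g\ge3$, take
$$
n=2,\qquad \xi=\theta_1\frac{(2g+1)\psi_2-(4g-1)\psi_1}{2g-2},\qquad a_1=0,\quad a_2=\frac1{2g},\qquad \nu=\frac1{4g(g-1)}.
$$
The class $\xi$ is minimal by Lemma~\ref{lemma:minimal}. It has dimension $2$, in agreement with \eqref{eq:dimension}. Note that
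\begin{gather}\label{eq:nu identities}
\nu_1+1=\nu,\qquad \nu_2+1=(2g-1)\nu,\qquad 4g(g-1)(\nu+1)=(2g-1)^2.
\end{gather}
The string and dilaton equations give the following integrals over $\oM_{g,2}$:
$$
\int\theta_1\psi_1^3=1,\quad \int\theta_1\psi_1^2\psi_2=2g-1,\quad \int\theta_0\psi_1^2=2g-2,\quad \int\theta_0\psi_1\psi_2=(2g-2)(2g-1).
$$
Therefore
$$
\int\xi\psi_1^2=2g,\qquad \int\xi\psi_1\psi_2=1-2g,\qquad \int\xi\psi_2^2=-4g,\qquad \int\xi\ok_1\psi_i=(2g-2)\int\xi\psi_i^2,
$$
and $\xi\ok_1^2=\xi\ok_2=0$. We have $(\nu_1)_2-(\nu)_2=-2\nu$ and $(\nu_2)_2-(\nu)_2=-(2g-1)\nu$, so by Lemma~\ref{lemma:minimal}
$$
\xi\ell_1=-\nu\,\xi\big(2\psi_1+(2g-1)\psi_2+(\nu+1)\ok_1\big).
$$
Using \eqref{eq:nu identities}, we find that the first two integrals in \eqref{eq:L1 conditions} are
\begin{align*}
&-\nu\big(4g-(2g-1)^2+(2g-1)^2\big)+4g\nu=0,\\
&\nu\big(2(2g-1)+4g(2g-1)+2(2g-1)^2\big)-8g(2g-1)\nu=0.
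\end{align*}
Subtracting them from the last integral in \eqref{eq:L1 conditions}, we get
$$
\int\xi\ell_1\ok_1+2\sum_{i=1}^2(1-a_i)\int\xi\psi_i^2=4(g-1)+2\big(2g-2(2g-1)\big)=0.
$$
It remains to compute $\int\xi\ell_2$. Put $s:=(2g-1)\nu$. Then $s^2=(\nu)_2$ and $s-\nu=\frac1{2g}$. Hence $(\nu_1)_3-(\nu)_3=-3s^2$ and $(\nu_2)_3-(\nu)_3=\frac{s^2}{2g}-2s^2-s$, which gives
$$
\int\xi\ell_2=-6gs^2-4g\Big(\frac{s^2}{2g}-2s^2-s\Big)=2s\big((g-1)s+2g\big)>0.
$$
By Lemma~\ref{lemma:criterion}, the CohFT $\hc$ has type $(g,2)$. This proves Part (1), and the same lemma gives the claim in Part (2) about the other genera.

\medskip

\noindent{\it\underline{Step 5}}. We compare the DZ hierarchies of $\hc$ and $c^W$, denoting their dependent variables by $\widehat w$ and $w$. In Steps 3 and 4 we have $k\le g-1$, so Lemma~\ref{lemma:polynomial} applies. The derivatives along $P$ kill $\cF_1$ and $\Phi$. Hence
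$$
(p,\widehat w)=(p,w)=u,\qquad (f_i,\widehat w)=(f_i,w)=y_i,
$$
and $\Phi=Q(\widehat w^\tp)$. The flows $\d v/\d t^\beta_0=e_\beta v_x$ preserve the ring of differential polynomials in $u$ and the~$y_i$. Therefore
\begin{gather}\label{eq:Miura}
\widehat w^\alpha=w^\alpha+\eps^{2g}\eta^{\alpha\beta}\d_x\frac{\d Q}{\d t^\beta_0}
\end{gather}
is a polynomial Miura transformation. The two CohFTs have the same genus $0$ part, so \eqref{eq:Miura} identifies their hierarchies and both pairs of Poisson operators.

The potential $\cF$ of $c^W$ already has the vanishing property that defines $\cF^\red$. So for $\hc$ we have $\cP=-\eps^{2g}Q$, and the $w^\alpha$ are the normal coordinates of both theories. By Lemma~\ref{lemma:TFT}, the theory $c^W$ satisfies all the constraints.

It remains to see that the operators of $c^W$ are polynomial. Since $\cF_1=\frac N{24}\log u_x$, the transformation $v\mapsto w$ changes only the last variable:
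$$
w^N=v^N+\frac{N\eps^2}{24}\sigma,\qquad \sigma:=\d_x^2\log u_x.
$$
In \eqref{eq:genus 0 operators} we have $K_j^{1\beta}=0$ for $\beta\ne N$, and
$$
K_1^{1N}=\d_x,\qquad K_2^{1N}=u\d_x+\frac{1-\delta}2u_x,\qquad K_2^{NN}=\frac{1-\delta}2(2v^N\d_x+v^N_x).
$$
No other entry contains $v^N$. So only the $(N,N)$ entry of $K_j$ changes, and it gains the term $\frac{N\eps^2}{24}(B_j-B_j^\dagger)$, where $B_j:=\d_x^2\circ u_x^{-1}\circ\d_x\circ K_j^{1N}$. The operator $B_1$ is selfadjoint, while
$$
B_2=\d_x^2\circ\frac u{u_x}\circ\d_x^2+\nu\d_x^3+\frac{1-\delta}2\d_x^2\circ\frac{u_{xx}}{u_x},\qquad B_2-B_2^\dagger=2\nu\d_x^3+\frac{1-\delta}2(2\sigma\d_x+\sigma_x).
$$
Thus $K_1^\DZ=K_1$, and $K_2^\DZ$ is obtained from $K_2|_{v=w}$ by adding $\frac{N(3-\delta)}{24}\eps^2\d_x^3$ to the $(N,N)$ entry. This is the genus $1$ operator of \cite{BB21}, which here is exact. The theorem is proved.

\medskip

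\section{Proof of Theorem~\ref{theorem:geometric}}\label{section:proof of geometric}

For Part (1) we take a product of two manifolds whose numbers \eqref{eq:defect} cancel, and we find a curve class in which $L_1$ detects only one of them. Parts (2) and (3) use minimal classes again.

\medskip

\noindent{\it\underline{Step 1}}. We construct $X$. For a closed simply connected symplectic $6$-manifold with $b_3=0$, the standard grading gives $\tr\mu^2=\frac{9+b_2}2$, while $\chi=2+2b_2$. Hence $D=4-\frac16\int c_1c_2$. Fine and Panov \cite{FP10} constructed such a manifold with $c_1=0$. Blowing up a point increases $b_2$ by one and preserves $\pi_1$, $b_3$, and $\int c_1c_2$. So there is such a manifold $M$ with
$$
b_2(M)\ge24,\qquad \int_Mc_1c_2=0,\qquad D(M)=4.
$$
Let $S$ be a projective K3 surface blown up at $b_2(M)-23$ distinct points. Then $\chi(S)=\frac12\chi(M)$ and $D(S)=2-\frac16\int_S(c_2+c_1^2)=-2$. For $X:=M\times S$, the K\"unneth and Whitney formulas give
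$$
D(X)=D(M)\chi(S)+\chi(M)D(S)=0.
$$
Thus $X$ satisfies $L_0$ for the standard grading.

\medskip

\noindent{\it\underline{Step 2}}. Let $E\subset S$ be an exceptional curve and $B:=(0,[E])\in H_2(X)$, so that $\int_Bc_1(X)=1$. We compute the part of $\cL_{1,1}|_{t=0}$ in the class $B$. We write $\chi:=\chi(M)$ and identify $E$ with its class in~$H^2(S)$.

Choose a compatible product almost complex structure that is the given complex structure on~$S$. Then $B$ is not a sum of two nonzero classes of holomorphic curves. The moduli space of stable maps in the class $B$ is $M\times\oM_{g,n}(S,E)$. Its virtual class is $[M]\times[\oM_{g,n}(S,E)]^{\mathrm{vir}}$ multiplied by the Euler class of $\mbE^\vee\otimes TM$; this is the degree $0$ case of the product formula, see \cite{HS24}. The Euler class is $1$ in genus $0$ and $c_3(M)-\lambda_1c_2(M)$ in genus $1$.

The curve $E$ is rigid and $E^2=-1$. Hence
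\begin{gather}\label{eq:genus 0 in class B}
\la v_1\ra_{0,B}=(v_1,1\otimes E),\qquad \la v_1,v_2\ra_{0,B}=-(\Pi v_1,v_2),
\end{gather}
where $\Pi$ is the orthogonal projection onto $U:=H^*(M)\otimes E$. In degree $0$ we have $\la E\ra^S_{1,0}=-\frac1{24}$ and $\la1\otimes E\ra_{1,0}=-\frac\chi{24}$. The genus $1$ topological recursion relation on $S$ gives
$$
\la\tau_1(c_1(S))\ra^S_{1,E}=\la E\ra^S_{1,0}+\frac{E^2}{24}=-\frac1{12}.
$$
Since $\int_Mc_1c_2=0$ and the point class of $S$ restricts to zero on $E$, we obtain
$$
\la\tau_1(c_1(X))\ra_{1,B}=-\frac\chi{12},\qquad \la c_1(X)^2\ra_{1,B}=0.
$$

Now take any admissible grading for which $L_0$ holds. Here $\delta=5$ and $\nu=-1$. By the dilaton and divisor equations, the genus $0$ part of $L_0$ says that $\la e_{\alpha_1},\ldots,e_{\alpha_n}\ra_{0,B}=0$ unless
$$
\sum_i\big(\mu_{\alpha_i}+\tfrac12\big)=(n-2)\nu+1.
$$
We apply this to \eqref{eq:genus 0 in class B}. For $n=1$ it shows that $\mu(1\otimes E)=-\frac32(1\otimes E)$, and for $n=2$ it shows that $\mu$ commutes with $\Pi$. Therefore the part of \eqref{eq:L1 at zero} in genus $1$ and class $B$ is
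$$
-\frac\chi{12}+\frac12\tr_U\Big(\mu^2-\frac14\Big)+\Big(\frac14-\frac94\Big)\Big(-\frac\chi{24}\Big)=\frac12\tr_U\Big(\mu^2-\frac14\Big).
$$
All the eigenvalues of $\mu$ lie in $\frac12+\mbZ$. On $U$ the eigenvalue $-\frac32$ occurs, and so does $\frac32$, because $\mu$ is skewsymmetric and $U$ is nondegenerate. Hence the last expression is at least $2$. This proves Part~(1).

\medskip

\noindent{\it\underline{Step 3}}. For a K3 surface, the Gromov--Witten classes of nonzero degree vanish. In degree $0$, the Euler class of $\mbE^\vee\otimes T$ is $c_2$ in genus $1$, and it is zero in higher genera by Mumford's relations. So the CohFT is $c^W$ with $W=H^2$ and $\delta=2$. For the Hodge grading $\tr\mu^2=4$ and $N=24$, so \eqref{eq:balance} holds.

Let $h=g$, and let all the $f_i$ be equal to a generator of $H^{0,2}$. Then $a_i=2$, $\nu=\frac12$, and $\nu_i=\frac32$. Condition \eqref{eq:dimension} becomes $k=g-1-n$, and $\ell_1=\frac{15}4\sum\psi_i-\frac34\kappa_1$.

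For $g\ge3$ take $n=g-2$ and $\xi=\theta_0\psi_2\cdots\psi_n$. Lemma~\ref{lemma:minimal} and the string and dilaton equations give $\int\xi\ell_1=3\sum_i\int\xi\psi_i>0$. By Lemma~\ref{lemma:criterion}, the CohFT $\hc$ has type $(g,1)$.

Now let $n=g-3$. For large $g$, independently of $n$, the class $\kappa_2$ and the quadratic monomials in $\kappa_1,\psi_1,\ldots,\psi_n$ are linearly independent in $H^4(\mathcal M_{g,n})$ \cite{Mil86,Loo96}. Comparing the coefficients of $\kappa_1^2$, then of $\kappa_1\psi_i$, and then of $\kappa_2$, we see that the classes
$$
\ell_1\kappa_1+3\kappa_2,\qquad \ell_1\psi_i+5\psi_i^2\quad(i\in[n]),\qquad \ell_2
$$
are linearly independent as well. By Poincar\'e duality, some compactly supported class on $\mathcal M_{g,n}$ pairs to $1$ with $\ell_2$ and to $0$ with the other classes. Its image $\xi\in H^*(\oM_{g,n})$ is a minimal class of dimension $2$. By Lemma~\ref{lemma:criterion}, the CohFT $\hc$ has type $(g,2)$. This proves Part (2).

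\medskip

\noindent{\it\underline{Step 4}}. Let $c$ be the CohFT formed by the degree $0$ Gromov--Witten classes of $\mbP^4$, and let $H$ be the hyperplane class. Take $p=H^4$ and $P'=\mbC H^3$. Conditions (a) and (b) are clear. For $g\ge1$, the coefficients of $H^0$ and $H^1$ in the Euler class of $\mbE^\vee\otimes T\mbP^4$ are polynomials in the lambda classes of degree at least $4g-1$. They vanish for dimension reasons, which gives (c).

Let $h=5$, $f_i=H^3$, and $\xi_n:=\theta_1\psi_1\cdots\psi_n/(8)_n\in H^*(\oM_{5,n})$. Define classes $I_{g,s,d}$ of curve degree $d$ by
$$
I_{g,s,0}:=c_{g,s},\qquad I_{5,s,1}:=\sum_{n=0}^s\frac1{n!}\Delta^{\xi_n}_{5,s},
$$
and let all the others be zero. Thus $I_{5,s,1}$ is the pullback of $\xi_n$ if $n$ of its arguments are $H$ and the rest are $1$, and it is zero if some argument is divisible by $H^2$.

The effectivity and mapping to a point axioms hold by definition. The motivic axiom holds because the classes are algebraic with rational coefficients. The covariance, fundamental class, splitting, and genus reduction axioms follow from Lemma~\ref{lemma:CohFT}, applied to all scalar multiples of $I_{5,*,1}$. The grading axiom requires $\xi_n$ to have dimension $(4-3)(1-5)+5=1$, which it does. The divisor axiom follows from $\pi_*\xi_{n+1}=\xi_n$, because pushforward along one marked point commutes with pullback along another.

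There are no genus $0$ classes of positive degree. So the descendant invariants of this system are the integrals of its classes against psi classes on $\oM_{g,s}$, and the unstable ones are zero. We have $\nu=-\frac12$, and the part of \eqref{eq:L1 at zero} in genus $5$ and degree $1$ reduces to its first term:
$$
\frac14\la\tau_2(1)\ra_{5,1}=\frac14\int_{\oM_{5,0}}\theta_1\kappa_1=\frac14\ne0.
$$
This proves Part (3).

\medskip

\end{document}
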